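\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cT{\mathcal T}
\def\cJ{\mathcal J}
\def\cB{\mathcal B}
\def\mR{\mathbf R}
\def\one{\mathbf 1}
\def\fm{\mathfrak m}
\def\ep{\varepsilon}
\def\lep{|\log\varepsilon|}
\def\pa{\partial}
\def\pt{\partial_t}
\def\nc{\nabla\!\cdot\!}
\def\cn{\!\cdot\!\nabla}
\def\tS{\widetilde S}
\def\tw{\widetilde w}
\def\tj{\widetilde\jmath}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Incompressible limit of the Gross--Pitaevskii equation]{Incompressible limit of the Gross--Pitaevskii equation with any diverging number of vortices}
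\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gross--Pitaevskii equation; quantized vortices; mean-field limit; low Mach number; time averaging; modulated energy.}
\subjclass{35Q55 (Primary) 35Q31, 35Q56, 76Y05 (Secondary)}

\begin{abstract}
We prove that the current of the two-dimensional Gross--Pitaevskii equation, with $N$ vortices of one sign and core size $\ep$, converges strongly and at an explicit rate to a smooth incompressible Euler flow in the whole range $1\ll N\ll1/\ep$. The data may carry sound waves as energetic as the mean flow. The limit was known for $N\gg\lep$ and for extremely slowly growing $N$. In between, the self-energy of the vortices is at least as large as the energy of the mean flow. We show that it does not act on that flow: its interaction with sound is small when \emph{averaged in time}, and its own stress is nearly isotropic because circulations are integers. For inhomogeneous condensates the method reaches the critical regime $N\sim\lep$, where the limit is a lake equation with a drift.
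\end{abstract}
\maketitle

\section{Introduction}
A superfluid that contains many quantized vortices is expected to move, on large scales, like an ideal incompressible fluid. The basic model is the Gross--Pitaevskii equation for $u:[0,T]\times\mR^2\to\mathbf C$,
\be\label{GP}
iN\pt u+\frac12\Delta u=\frac{|u|^2-1}{2\ep^2}\,u .
\ee
Here $\ep$ is the size of a vortex core, the integer $N$ is the degree of $u$ at infinity, and time is scaled so that the vortices have speed of order one. Identify $\mR^2$ with $\mathbf C$, and let $U$ be a smooth function equal to $\bigl((x-x_*)/|x-x_*|\bigr)^N$ outside a disc, for some point $x_*$. Every datum in $U+H^1$ generates a unique global solution in $C(\mR;U+H^1)$, by Bethuel and Smets \cite{BS}. We work with smooth solutions,
\be\label{class}
u-U\in C^1([0,T];H^\infty),\qquad H^\infty:=\textstyle\bigcap_kH^k(\mR^2).
\ee
No Sobolev norm of $u-U$ will enter the estimates.

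The density $\rho:=|u|^2$, the current $j:=\mathrm{Im}(\bar u\nabla u)$ and the stress $S:=\mathrm{Re}(\nabla u\otimes\nabla\bar u)$ satisfy
\be\label{laws}
N\pt\rho+\nc j=0,\qquad
N\pt j+\nc S=\nabla\Bigl(\frac{\Delta\rho}4-\frac{\rho^2-1}{4\ep^2}\Bigr).
\ee
This is a compressible fluid with momentum $j/N$ and Mach number
\[M:=\ep N.\]
Its slow motion should obey the incompressible Euler equations
\be\label{Euler}
\pt v+v\cn v+\nabla p=0,\qquad v=\frac{x^\perp}{2\pi|x|^2}*\omega,\qquad\omega(0)=\omega_0,
\ee
where $x^\perp=(-x_2,x_1)$ and $\omega=\curl v$. Its fast motion should obey the acoustic equations
\be\label{sound}
M\pt\sigma+\Delta\psi=0,\qquad M\pt\psi+\frac\sigma2=0,\qquad(\sigma,\psi)(0)=(\sigma_0,\psi_0).
\ee
We compare $u$ with these two motions through the modulated energy
\be\label{def:E}
\cE:=\int\frac12|\nabla u-iNVu|^2+\frac{a^2}{4\ep^2}\,dx,\qquad
V:=v+\nabla\psi,\quad a:=\rho-1-M\sigma .
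\ee
Each vortex contributes a self-energy of about $\pi\lep$ to $\cE$, whereas the energy scale of the mean flow is $N^2$.

\begin{theorem}\label{thm:main}
Let $\omega_0\in C_c^\infty(\mR^2)$ be nonnegative with integral $2\pi$, let $\sigma_0,\psi_0$ be real Schwartz functions, and let $T>0$. There are constants $N_0,C$, depending only on these data, with the following property. Let $N_0\le N\le1/\ep$, and let $u$ solve \eqref{GP}, \eqref{class} with
\be\label{prepared}
\cE(0)\le\pi N\lep+\delta_0^2N^2\qquad\mbox{for some }\delta_0\in[0,1].
\ee
Set $\delta:=\delta_0+\sqrt{(\log N)/N}+M^{1/4}$. Then for all $t\in[0,T]$,
\begin{itemize}
\item (propagation of the energy bound)
\be\label{main:E}\cE(t)\le\pi N\lep+C\delta^2N^2;\ee
\item (strong convergence of current and density)
\be\label{main:j}
\Bigl\|\frac jN-v-\nabla\psi\Bigr\|_{L^2+L^{4/3}}+\Bigl\|\frac{\rho-1}M-\sigma\Bigr\|_{L^2}\le C\delta .
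\ee
\end{itemize}
If $\sigma_0=\psi_0=0$, the term $M^{1/4}$ in $\delta$ can be replaced by $M$.
\end{theorem}
\begin{proof}
Both estimates are contained in Theorem \ref{thm:uniform} together with \eqref{def:m}. The main step is the stress estimate of Theorem \ref{thm:stress}. Data satisfying \eqref{prepared} with $\delta_0=O(N^{-1/2})$ are constructed in Remark \ref{rem:data}.
\end{proof}

In particular, suppose $N\to\infty$, $\ep N\to0$ and $\delta_0\to0$. Then $N^{-1}\curl j\to\omega$ in distributions, uniformly on $[0,T]$. Since the sound disperses, also $j/N\to v$ in $L^{4/3}_{\rm loc}$ at each $t>0$. No relation between $N$ and $\lep$ is required, and nothing is assumed about the distances between vortices.

For bounded $N$, the vortices of \eqref{GP} follow the Kirchhoff point vortex system. This is due to Colliander and Jerrard \cite{CJ} and Lin and Xin \cite{LX}, and in the whole plane to Bethuel, Jerrard and Smets \cite{BJS}. Jerrard and Spirn made the approximation quantitative \cite{JS1} and deduced the Euler limit \cite{JS2}. They follow each vortex separately, which restricts $N$ to grow like an iterated logarithm of $1/\ep$. At the other end, Serfaty \cite{Se} proved the Euler limit for
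\[\lep\ll N\ll1/\ep\]
by a modulated energy argument, for a wider class of Euler flows than ours. Duerinckx and Serfaty \cite{DS} treated inhomogeneous condensates in the same range. For dissipative Ginzburg--Landau flows, both papers also reach $N=O(\lep)$, by subtracting the self-energy from $\cE$ and using the dissipation. For the Gross--Pitaevskii equation they leave that regime open, and to our knowledge it has remained so.

The obstacle can be seen in one line. To leading order,
\be\label{def:tS}
\frac{d\cE}{dt}\approx-\int\nabla v:\tS\,dx,\qquad
\tS:=\mathrm{Re}\bigl((\nabla u-iNVu)\otimes\overline{(\nabla u-iNVu)}\bigr).
\ee
The obvious bound $C\cE$ for the right side is of size at least $N\lep$. It is $o(N^2)$ only if $N\gg\lep$.

We remove this obstacle with an idea that Cheng \cite{Ch} used for the compressible Euler equations at low Mach number. The divergence-free part of the flow is slow, because the singular pressure drops out of its equation. The gradient part is the time derivative of a small quantity. Hence their interaction is small after an integration by parts in time. In our problem the slow part is a singular vortex field, but it is still slow compared with sound at every length scale above $\ep N^4$. This handles all but $O(\log N)$ of the roughly $\lep$ dyadic scales, without locating any vortex (Lemma \ref{fs:lemma}). For well separated vortices, time averages of the current were already used in \cite{CJ,JS1}.

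The interaction of the slow part with itself needs a second argument, which appears to be new (Lemma \ref{ss:lemma}). We write both the energy and the stress as integrals of $n^2$, where $2\pi n$ is the circulation around an ellipse of variable center, size and orientation. This is a variant of the Fefferman--de la Llave decomposition of the Coulomb kernel \cite{FL}. In the splitting $n^2=n+n(n-1)$, the first term gives the self-energy and an isotropic stress. The second is nonnegative for integers $n$, so its stress is bounded by its energy. This takes the place of the vortex ball construction \cite{Je,Sa} and of the commutator estimate for point charges \cite{Se2}. It also allows vortex--antivortex pairs to appear during the evolution. The way we include sound in a modulated energy is classical; see Masmoudi \cite{Ma}.

The article is organized as follows. Section \ref{sec:circ} expresses the Helmholtz projection through circulations and shows what is controlled by the energy in excess of $\pi N\lep$. Section \ref{sec:nonlinear} estimates the slow-slow and fast-slow interactions. Section \ref{sec:energy} closes the energy estimate. Section \ref{sec:lake} treats inhomogeneous condensates.

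We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mR^2)$. A \emph{coefficient} is a real function that ranges in a bounded subset of $\mR+H^\infty$, independent of $\ep,N,t$. Constants $c,C$ never depend on $\ep$, $N$ or $u$, and $N_0$ is enlarged finitely many times. We use freely the embedding $L^{4/3}\subset H^{-1/2}$ and Bernstein's inequalities: if $\Pi$ is the Fourier projection onto a subset of $\{|\xi|\le R\}$, then
\[
\|\Pi f\|_{L^4}\le CR^{1/2}\|f\|,\qquad\|\Pi f\|\le CR^{1/2}\|f\|_{L^{4/3}},\qquad\|\Pi f\|\le CR\|f\|_{L^1}.
\]
Finally, the solution of \eqref{Euler} is global and smooth, and $\omega$ stays compactly supported. Thus $v=x^\perp/|x|^2+O(|x|^{-2})$ at infinity, so that $\cE$ is finite, and the entries of $\nabla v$, $\pt v$ and $\pt\nabla v$ are bounded in $H^\infty$ on $[0,T]$.

\section{Circulation Estimates and Helmholtz Decomposition}\label{sec:circ}
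In this section and the next we assume
\be\label{dilute}N_0\le N\le\ep^{-1/20}.\ee
Larger $N$ will be easy. We also carry a weight $A=e^h$, with $h$ in a bounded subset of $C_c^\infty(\mR^2)$, for use in Section \ref{sec:lake}. \emph{For Theorem \ref{thm:main}, take $A\equiv1$.} When $A\not\equiv1$ we always have $\sigma=\psi=0$.

Time is frozen in this section. We use that $V$ is bounded in $L^4\cap L^\infty$, that $\sigma$ is bounded in $L^2$, and that $\curl V=\omega$ is bounded in $L^1\cap L^\infty$ with integral $2\pi$.

There are three natural versions of the modulated current, all in $L^2$:
\[
z:=\frac{j-N\rho V}{|u|},\qquad w:=j-NV,\qquad\tw:=\tj-NV\quad\mbox{with}\quad\tj:=\frac j{\max(\rho,1/4)} .
\]
We set $z=0$ where $u=0$. The first appears in the energy, the second obeys the conservation laws, and the third comes from a field with quantized circulation. Since $\nabla u-iNVu=(\nabla|u|+iz)u/|u|$ where $u\neq0$, and $\nabla u=0$ almost everywhere on $\{u=0\}$,
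\be\label{tS:z}\tS=\nabla|u|\otimes\nabla|u|+z\otimes z .\ee
The modulated energy, which agrees with \eqref{def:E} when $A\equiv1$, is
\be\label{def:EA}
\cE:=G+\frac12\|A^{1/2}z\|^2,\qquad G:=\int\frac A2\bigl|\nabla|u|\bigr|^2+\frac{A^2a^2}{4\ep^2}\,dx .
\ee
We also need
\[
G_0:=\int\frac12\bigl|\nabla|u|\bigr|^2+\frac{(\rho-1)^2}{4\ep^2}\,dx\le C(G+N^2),\qquad
\ell:=\|\rho-1\|\le2\ep\sqrt{G_0}.
\]
The pairing of the vortex density $\curl j/2\pi$ with a coefficient $g$ is
\be\label{def:J}
\cJ(g):=\frac1{2\pi}\Bigl(N\int g\,\omega\,dx-\langle\nabla^\perp g,w\rangle\Bigr),\qquad\mbox{so that }\cJ(1)=N .
\ee
The excess energy $Y$, and the quantity $\cD$ that will bound all errors, are
\be\label{def:Y}
Y:=\cE-\pi\lep\,\cJ(A),\qquad\cD:=\max(Y,0)+N\log N .
\ee

Let $\cP$ be the $L^2$ projection onto divergence-free fields and $\cQ:=I-\cP$. Write $f^P=\cP f$ and $f^Q=\cQ f$. We first express $\cP$ through circulations. Let $K:=\{2x_1^2+x_2^2/2\le1/\pi\}$, an ellipse of area one. Let $K_{s,\theta}:=sR_\theta K$, where $R_\theta$ is the rotation by $\theta$. Define
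\[
\cT f(x)=\cT_{s,\theta}f(x):=\frac1{2\pi s}\oint_{\pa(x+K_{s,\theta})}f\cdot dl=\frac1{2\pi s}\,\one_{K_{s,\theta}}*\curl f\,(x).
\]
This is convolution with a vector measure of mass at most $C$, supported in $\{|x|\le Cs\}$. So $\cT$ and $\cT^*$ are bounded on every Lebesgue space, uniformly in $s,\theta$. Since $|\widehat{\one_K}(\xi)|\le C(1+|\xi|)^{-3/2}$, the symbol of $\cT$ is bounded by
\be\label{symbol}C\min\bigl(s|\xi|,(s|\xi|)^{-1/2}\bigr).\ee
In particular,
\be\label{smoothing}\|\cT f\|\le Cs^{-1/2}\|f\|_{H^{-1/2}}\qquad\mbox{for }s\le1 .\ee
Let $d\nu:=s^{-1}ds\,d\theta$. For $I\subset(0,\infty)$, the symbol $\int_I d\nu$ denotes integration over $s\in I$ and $\theta\in[0,2\pi]$.

\begin{proposition}\label{prop:ellipse}
Let $E_0=I$, $E_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, $E_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and let $\phi_0=1$, $\phi_1=-3\cos2\theta$, $\phi_2=-3\sin2\theta$. Then, as quadratic forms on $L^2$,
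\[\cP E_i\cP=\int_{(0,\infty)}\phi_i\,\cT^*\cT\,d\nu,\qquad i=0,1,2 .\]
\end{proposition}
\begin{proof}
Let $B$ be the disc of area one. Write $\xi=|\xi|(\cos\alpha,\sin\alpha)$ and $\zeta:=\mathrm{diag}(2^{-1/2},2^{1/2})R_{-\theta}\xi$. With $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, the symbol of $\cT^*\cT$ is $(2\pi)^{-2}s^2|\widehat{\one_B}(s\zeta)|^2\,\xi^\perp\otimes\xi^\perp$. Plancherel's theorem gives $\int_0^\infty s|\widehat{\one_B}(s\zeta)|^2ds=2\pi|\zeta|^{-2}$. So the integral in the statement is $\cP$ times the scalar multiplier $\frac1{2\pi}\int_0^{2\pi}\phi_i\,|\xi|^2|\zeta|^{-2}d\theta$. Now
\[
\frac{|\xi|^2}{|\zeta|^2}=\frac1{\frac54-\frac34\cos2(\alpha-\theta)}=1+2\sum_{k\ge1}3^{-k}\cos2k(\alpha-\theta).
\]
The multiplier therefore equals $1$, $-\cos2\alpha$ and $-\sin2\alpha$ for $i=0,1,2$. These are the values of $\xi^\perp\cdot E_i\xi^\perp/|\xi|^2$.
\end{proof}

A vortex has the same energy at each dyadic scale, so we use a norm that does not add up the scales. Let
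\[\eta:=N^{-2},\qquad0<r\le\eta,\qquad J:=\lfloor\log_2(\eta/r)\rfloor .\]
For $0\le k\le J+1$, define sets of frequencies $\Omega_k$ and intervals of lengths $I_k$ by
\[
\begin{array}{lll}
\Omega_0=\{\eta|\xi|\le1\},&I_0=(\eta,\infty),&\\[2pt]
\Omega_k=\{2^{k-1}<\eta|\xi|\le2^k\},\quad&I_k=(2^{-k}\eta,2^{1-k}\eta),\quad&1\le k\le J,\\[2pt]
\Omega_{J+1}=\{\eta|\xi|>2^J\},&I_{J+1}=(0,r).&
\end{array}
\]
Let $\Pi_k$ be the Fourier projection onto $\Omega_k$, and set
\[L:=I-\Pi_{J+1},\qquad\|f\|_*:=\max_{0\le k\le J+1}\|\Pi_kf\|\le\|f\| .\]

\begin{proposition}\label{prop:star}
Let $f\in L^2$, let $g$ be a coefficient, let $r\le s\le\eta$ and $0\le k\le J+1$. With constants independent of $r$,
\begin{gather}
\|gf\|_*+\|f\|_{H^{-1/2}}+r^{1/2}\|Lf\|_{L^4}\le C\|f\|_*,\label{star:a}\\
\textstyle\sum_l\|\Pi_l\cQ(gf^P)\|\le C\|f\|_*,\label{star:b}\\
\|\cT f\|\le C\|f\|_*,\qquad\|\cT(gf)-g\cT f\|\le Cs^{1/2}\|f\|_*,\label{star:c}\\
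c\|\Pi_kf^P\|^2\le\int_{I_k}\|\cT f\|^2d\nu\le C\|f\|_*^2.\label{star:d}
\end{gather}
\end{proposition}
\begin{proof}
For $k>l$ we have $\|\Pi_k(g\Pi_lf)\|\le C\eta2^{-k}\|\nabla(g\Pi_lf)\|\le C2^{l-k}\|\Pi_lf\|$. By duality, $\Pi_kg\Pi_l$ has norm at most $C2^{-|k-l|}$ for all $k,l$. This bounds $\|gf\|_*$. The other two terms of \eqref{star:a} are bounded by geometric series, the last one after Bernstein's inequality.

Since $\nc(gf^P)=\nabla g\cdot f^P$, the $l$-th term of \eqref{star:b} is at most $C2^{-l}\|\nabla g\cdot f^P\|_*$ for $l\ge1$. The term $l=0$ is at most $\|gf^P\|_*$. So \eqref{star:b} follows from \eqref{star:a}.

The first bound in \eqref{star:c} follows from \eqref{symbol}. The commutator in \eqref{star:c} has norm at most $Cs$ on $L^2$, by the mass and support of the kernel. By \eqref{smoothing} it has norm at most $Cs^{-1/2}$ from $H^{-1/2}$ to $L^2$. On $\Pi_lf$ it is therefore bounded by
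\[C\min(s,s^{-1/2}2^{-l/2})\|f\|_*\le Cs^{5/8}2^{-l/8}\|f\|_*,\]
which we sum over $l$.

The upper bound in \eqref{star:d} follows from \eqref{star:c} if $1\le k\le J$. For $k=0$ and $k=J+1$, integrating the square of \eqref{symbol} gives the multipliers $C\min(1,(\eta|\xi|)^{-1})$ and $C\min(1,r^2|\xi|^2)$, whose suprema over the $\Omega_l$ have bounded sum. For the lower bound, note that $\int_0^{2\pi}\cT^*\cT d\theta$ is $\cP$ times a multiplier $m(s|\xi|)$, where $m\ge0$ is real analytic and not identically zero. If $0\ne\xi\in\Omega_k$, then $|\xi|I_k$ contains an interval $(\tau,2\tau)$ with $1/4\le\tau\le1$. For such $\tau$ we have $\int_\tau^{2\tau}m(s)s^{-1}ds\ge c$.
\end{proof}

From now on we require
\be\label{cond:r}\ep(G_0+N^2)\le r\le\eta,\ee
which implies $\ell\le r/N$. We put
\be\label{def:Z}
Z:=\|z\|_*+\sqrt N,\qquad\gamma(s):=\Bigl(\frac\ell s\Bigr)^{1/2}+s^{1/2},\qquad\mbox{so}\quad\int_{(r,\eta)}\gamma\,d\nu\le\frac C{\sqrt N}.
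\ee

\begin{lemma}\label{lem:currents}
Under \eqref{cond:r}, for every coefficient $g$,
\[
\|w-z\|_{L^{4/3}}+\|\tw-z\|_{L^{4/3}}\le C\ell^{1/2}Z,\qquad\|w\|_{H^{-1/2}}\le CZ,
\]
and $|\cJ(g)|\le C(N+Z)$.
\end{lemma}
\begin{proof}
Let $\beta:=\bigl||u|-1\bigr|$. Both $\beta$ and $\beta^2$ are at most $|\rho-1|$, so $\|\beta\|\le\ell$ and $\|\beta\|_{L^4}\le\ell^{1/2}$. Using $j=|u|z+N\rho V$, and treating $|u|\ge1/2$ and $|u|<1/2$ separately, we get
\be\label{pointwise}|w-z|+|\tw-z|\le3\beta|z|+3N|\rho-1||V| .\ee
The $L^{4/3}$ norm of the right side is at most
\[C\bigl(\ell\|Lz\|_{L^4}+\ell^{1/2}\|\Pi_{J+1}z\|+N\ell\bigr).\]
This is at most $C\ell^{1/2}Z$, by \eqref{star:a}, $N\le r^{-1/2}$ and $\ell\le r$. The other two bounds follow from \eqref{star:a} and \eqref{def:J}.
\end{proof}

Next we use quantization. Define
\[
n=n_{s,\theta}(x):=\frac1{2\pi}\oint_{\pa(x+K_{s,\theta})}\tj\cdot dl,\qquad q:=\frac{n(n-1)}{s^2},\qquad X:=\int_{(r,\eta)}\|q\|_{L^1}\,d\nu .
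\]

\begin{lemma}\label{lem:quant}
Assume \eqref{cond:r} and $r\le s\le\eta$. Then $n$ is an integer outside a set $\cB$ of measure at most $Crs$, and the negative part of $q$ satisfies $\|q_-\|_{L^1}\le Cr/s$. Moreover, for every coefficient $g$,
\begin{gather}
\|\cT z-n/s\|\le C\gamma(s)Z,\label{Tz:n}\\
\Bigl|\int g\,(\cT z)^2dx-\cJ(g)-\int g\,q\,dx\Bigr|\le C\gamma(s)Z^2.\label{quant}
\end{gather}
\end{lemma}
\begin{proof}
Let $\cB$ be the set of $x$ such that $|u|<1/2$ somewhere on the curve $\pa(x+K_{s,\theta})$. For $x\notin\cB$, the number $n$ is the winding number of $u$ along this curve. For $x\in\cB$ we claim, as in \cite{Je}, that
\[
\int_{\pa(x+K_{s,\theta})}\frac12\bigl|\pa_l|u|\bigr|^2+\frac{(\rho-1)^2}{4\ep^2}\,dl\ge\frac c\ep ,
\]
where $\pa_l$ is the derivative along the curve. If $|u|\le3/4$ on the whole curve, this holds because its length is at least $cs\ge c\ep$. Otherwise $|u|$ passes from $1/2$ to $3/4$, and there the integrand is at least $c\ep^{-1}\bigl|\pa_l|u|\bigr|$. Integration in $x$ gives $c|\cB|/\ep\le CsG_0$, and so $|\cB|\le Crs$. Now $n(n-1)$ is nonnegative for integers and at least $-1/4$ for all reals. This bounds $q_-$.

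We have $\cT\tw=n/s-N\cT V$ and $N\|\cT V\|\le CNs\|\omega\|\le Cs^{1/2}$. So \eqref{Tz:n} follows from \eqref{smoothing} and Lemma \ref{lem:currents}. Together with \eqref{star:c} it gives
\[\|(\cT z)^2-q-s^{-2}n\|_{L^1}=\|(\cT z)^2-(n/s)^2\|_{L^1}\le C\gamma(s)Z^2 .\]
It remains to compare $s^{-2}\int gn\,dx$ with $\cJ(g)$. The function $\mu:=\curl\tj/2\pi$ is bounded and supported in the compact set $\{|u|\le1/2\}$. Its integral is the degree $N$, and $n=\one_{K_{s,\theta}}*\mu$. Let $g':=s^{-2}\one_{K_{s,\theta}}*g$. Since $\curl\tw=2\pi\mu-N\omega$ has integral zero,
\[
s^{-2}\int gn\,dx=\int g'\mu\,dx=\frac1{2\pi}\Bigl(N\int g'\omega\,dx-\langle\nabla^\perp g',\tw\rangle\Bigr).
\]
We have $\|g'-g\|_{H^2}\le Cs$. By Lemma \ref{lem:currents}, the last expression differs from $\cJ(g)$ by at most $C(Ns+sZ+\ell^{1/2}Z)\le C\gamma(s)Z$.
\end{proof}

The next proposition says that the excess energy controls everything except the sum over scales of the self-energy.

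\begin{proposition}\label{prop:coercive}
Assume \eqref{dilute} and $Y\le N^3$. Then $r:=\ep N^4$ satisfies \eqref{cond:r}, and with this choice
\[G+Z^2+X+\|z^Q\|^2\le C\cD .\]
\end{proposition}
\begin{proof}
First let $r$ be any number satisfying \eqref{cond:r}. Put $y:=A^{1/2}z$ and
\[F:=\|y^Q\|^2+\int_{I_0\cup I_{J+1}}\|\cT y\|^2d\nu+X .\]
For $r\le s\le\eta$, estimates \eqref{star:c} and \eqref{quant} give
\be\label{Ty}\|\cT y\|^2=\cJ(A)+\int Aq\,dx+O(\gamma(s)Z^2),\ee
and $\int Aq\,dx\ge c\|q\|_{L^1}-Cr/s$ by Lemma \ref{lem:quant}. Proposition \ref{prop:ellipse} gives $\cE=G+\frac12\|y^Q\|^2+\frac12\int_{(0,\infty)}\|\cT y\|^2d\nu$. Hence
\be\label{lower}
\cE-\pi\log(\eta/r)\cJ(A)\ge G+cF-C-CN^{-1/2}Z^2 .
\ee
On the other hand, \eqref{star:a}, \eqref{star:d} and \eqref{Ty} give
\[\|z\|_*^2\le C\|y\|_*^2\le C\bigl(F+|\cJ(A)|+N^{-1/2}Z^2\bigr).\]
Here $|\cJ(A)|\le C(N+Z)$ and $Z\le N^{-1/2}Z^2$. For $N\ge N_0$ we conclude that $Z^2\le C(F+N)$. Writing $z=A^{-1/2}(y^P+y^Q)$ and using \eqref{star:b}, we also get $\|z^Q\|^2\le C(F+N)$.

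The last term of \eqref{lower} can now be absorbed. The left side of \eqref{lower} equals $Y+\pi\Lambda\cJ(A)$, where $\Lambda:=\log(N^2r/\ep)\ge1$. We bound $\Lambda|\cJ(A)|$ by $C\Lambda(N+Z)$ and use Young's inequality to obtain
\be\label{coer:r}
G+Z^2+X+\|z^Q\|^2\le C\bigl(\max(Y,0)+N\Lambda+\Lambda^2\bigr).
\ee

It remains to choose $r$. From \eqref{pointwise} and $\ell\le C\ep(N+\sqrt\cE)$,
\[\|w\|_{L^1(\mathrm{supp}\,h)}\le C(1+\ell^{1/2})\|z\|+CN\ell\le C(N+\cE^{3/4}).\]
So $Y\le N^3$ implies $\cE\le N^3+C\lep(N+\cE^{3/4})$, and therefore
\be\label{crude}\cE\le C(N^3+\lep^4)\le C\ep^{-3/20}.\ee
Thus $r=\ep(G_0+N^2)\le C\ep^{17/20}$ satisfies \eqref{cond:r}. With this $r$, \eqref{coer:r} gives $G_0\le CN^3+C\log^2(G_0+N^2)$, whence $G_0\le CN^3$. It follows that $r=\ep N^4$ satisfies \eqref{cond:r} as well. For this choice $\Lambda=6\log N$, and \eqref{coer:r} is the claim.
\end{proof}

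As a first application, the excess energy controls the current in a strong norm.

\begin{corollary}\label{cor:strong}
Under the assumptions of Proposition \ref{prop:coercive}, we have $\|w\|_{L^2+L^{4/3}}\le C\sqrt\cD$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:currents} and Proposition \ref{prop:coercive}, it suffices to bound $z^P=\int_{(0,\infty)}\cT^*\cT z\,d\nu$. The integral over $I_0\cup I_{J+1}$ defines an operator between $0$ and $I$, so by \eqref{star:d} it contributes at most $CZ$ in $L^2$. On $(r,\eta)$ we replace $\cT z$ by $n/s$, which by \eqref{Tz:n} costs at most $CZ$ in $L^2$. Since $n$ is an integer off $\cB$,
\[\int|n|^{4/3}dx\le\|n\|^2+|\cB|\le Cs^2Z^2,\qquad\mbox{so}\qquad\|n/s\|_{L^{4/3}}\le Cs^{1/2}Z^{3/2}.\]
The remaining integral is thus at most $C\eta^{1/2}Z^{3/2}$ in $L^{4/3}$. This is at most $CZ$, because $Z^2\le CN^3$.
\end{proof}

\section{Estimates on Nonlinear Interaction}\label{sec:nonlinear}
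We now let time vary. The dynamics enters through two equations,
\begin{gather}
\nc w+\nabla h\cdot w=-N\pt a,\label{eq:fast}\\
N\pt w^P=-\cP\Bigl(\nc S+S\nabla h+\frac{a^2}{4\ep^2}\nabla A+N^2\pt v\Bigr).\label{eq:slow}
\end{gather}
For $A\equiv1$ they follow from \eqref{laws} and \eqref{sound}. The first says that the divergence of $w$ is essentially a time derivative. The second is the vorticity equation, from which $\cP$ has removed the singular pressure.

\begin{theorem}\label{thm:stress}
Assume \eqref{class}, \eqref{dilute}, \eqref{eq:fast} and \eqref{eq:slow}, and suppose $Y\le N^3$ on $[0,t]\subset[0,T]$. Let $\Sigma$ be a symmetric matrix field such that the entries of $\Sigma$ and $\pt\Sigma$ are coefficients. Then
\[
\Bigl|\int_0^t\Bigl(\int\Sigma:\tS\,dx-\pi\lep\,\cJ(\tr\Sigma)\Bigr)dt'\Bigr|\le C+C\int_0^t\cD\,dt' .
\]
\end{theorem}

Throughout the proof $r=\ep N^4$, so the projections $\Pi_k$ do not depend on time. By \eqref{tS:z}, the main part of $\int\Sigma:\tS\,dx$ is
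\be\label{split}
\langle\Sigma z,z\rangle=\underbrace{\langle\Sigma z^P,z^P\rangle}_{\mbox{slow-slow}}+\underbrace{2\langle\Sigma z^P,z^Q\rangle}_{\mbox{fast-slow}}+\underbrace{\langle\Sigma z^Q,z^Q\rangle}_{\mbox{fast-fast}} .
\ee
The last term is $O(\cD)$ by Proposition \ref{prop:coercive}. The other two involve $z^P$, whose squared $L^2$ norm includes the self-energy. Each is treated in a lemma, under the assumptions of the theorem.

\begin{lemma}\label{ss:lemma}
At each time,
\[\bigl|\langle\Sigma z^P,z^P\rangle-\pi\lep\,\cJ(\tr\Sigma)\bigr|\le C\cD .\]
\end{lemma}
\begin{proof}
Write $\Sigma=\sum_{i=0}^2g_iE_i$, so that $\tr\Sigma=2g_0$. By \eqref{star:b}, we have $|\langle\cQ(g_iz^P),E_iz^P\rangle|\le CZ^2$. Proposition \ref{prop:ellipse} and $\cT z^P=\cT z$ then give
\[
\langle g_iE_iz^P,z^P\rangle=\int_{(0,\infty)}\phi_i\,\langle\cT(g_iz^P),\cT z\rangle\,d\nu+O(Z^2).
\]
By \eqref{star:d} and \eqref{star:a}, the scales outside $(r,\eta)$ contribute $O(Z^2)$. For $s\in(r,\eta)$, estimates \eqref{star:c} and \eqref{quant} give
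\[\langle\cT(g_iz^P),\cT z\rangle=\cJ(g_i)+\int g_iq\,dx+O(\gamma(s)Z^2).\]
The number $\cJ(g_i)$ does not depend on $\theta$, and $\phi_1,\phi_2$ have mean zero. Therefore
\[\langle\Sigma z^P,z^P\rangle=2\pi\log(\eta/r)\cJ(g_0)+O(X+Z^2).\]
Finally, $\log(\eta/r)=\lep-6\log N$ and $|\cJ(g_0)|\log N\le C(N+Z)\log N\le C\cD$.
\end{proof}

The fast-slow term is estimated after integration in time, following the idea of \cite{Ch}.

\begin{lemma}\label{fs:lemma}
We have
\[\Bigl|\int_0^t\langle\Sigma z^P,z^Q\rangle\,dt'\Bigr|\le C+C\int_0^t\cD\,dt' .\]
\end{lemma}
\begin{proof}
We first replace $z^P$ by a field whose time derivative is known. Let $b:=Lw^P$. By Bernstein's inequality and Lemma \ref{lem:currents},
\[\|z^P-b\|\le\|\Pi_{J+1}z\|+Cr^{-1/2}\|z-w\|_{L^{4/3}}\le CZ .\]
Hence $\|b\|_*+\|\Sigma b\|_*\le CZ$. Define
\[\varphi:=\Delta^{-1}\nc(L-\Pi_0)(\Sigma b),\qquad\mbox{so that}\qquad\nabla\varphi=\cQ(L-\Pi_0)(\Sigma b).\]
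The spectrum of $\varphi$ lies in $\{1\le|\xi|\le1/r\}$, and \eqref{star:a} gives
\be\label{phi}\|\varphi\|_{H^{1/2}}+r^{1/2}\|\nabla\varphi\|_{L^4}\le CZ .\ee
The field $\Sigma z^P$ differs from $(L-\Pi_0)(\Sigma b)$ by at most $CZ$ in $L^2$, and $\|z^Q\|\le C\sqrt\cD$. So
\[
\langle\Sigma z^P,z^Q\rangle=\langle\nabla\varphi,z\rangle+O(\cD)=\langle\nabla\varphi,w\rangle+O(\cD),
\]
where the second step uses \eqref{phi} and Lemma \ref{lem:currents}. The same two estimates give $|\langle\varphi\nabla h,w\rangle|\le CZ^2$. By \eqref{eq:fast} we arrive at
\be\label{byparts}
\begin{split}
\langle\Sigma z^P,z^Q\rangle&=N\langle\varphi,\pt a\rangle+O(\cD)\\
&=\frac d{dt}N\langle\varphi,a\rangle-N\langle\pt\varphi,a\rangle+O(\cD).
\end{split}
\ee

Next we show that $\varphi$ is slow. Since $|\nabla u|\le\bigl|\nabla|u|\bigr|+|z|+N|u||V|$, we have $|S|\le C(f_1^2+f_2^2)$ with
\[
f_1:=|Lz|+N|V|,\qquad f_2:=\bigl|\nabla|u|\bigr|+|\Pi_{J+1}z|+N|\rho-1||V| .
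\]
Using $N\le r^{-1/2}$ and $N\ell\le1$, we get $\|f_1\|_{L^4}^2\le C\cD/r$ and $\|f_2\|^2\le C\cD$. So $S$ is the sum of a term of size $C\cD/r$ in $L^2$ and a term of size $C\cD$ in $L^1$. Also $\|\ep^{-2}a^2\|_{L^1}\le C\cD$ and $N^2\|\pt v\|\le C/r$. The projection $L$ maps $L^1$ to $L^2$ with norm at most $C/r$. Hence \eqref{eq:slow} yields $N\|\pt b\|_{H^{-1}}\le C\cD/r$, and
\[N\|\pt\varphi\|\le CN\bigl(\|b\|_{H^{-1}}+\|\pt b\|_{H^{-1}}\bigr)\le C\cD/r .\]

Finally, $\|a\|\le C\ep\sqrt G\le C\ep N^{3/2}\le Cr$. Therefore
\[N|\langle\pt\varphi,a\rangle|\le C\cD,\qquad N|\langle\varphi,a\rangle|\le CNZ\,\ep N^{3/2}\le C\ep N^4\le C .\]
Integrating \eqref{byparts} in time proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stress}]
By \eqref{tS:z}, $\int\Sigma:\tS\,dx=\langle\Sigma z,z\rangle+O(G)$, and $G\le C\cD$. Apply Lemma \ref{ss:lemma}, Lemma \ref{fs:lemma} and Proposition \ref{prop:coercive} to the three terms of \eqref{split}.
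\end{proof}

\section{A Priori Energy Estimates and Strong Convergence}\label{sec:energy}
In this section $A\equiv1$, so $Y=\cE-\pi N\lep$, and we allow all $N_0\le N\le1/\ep$.

We need two facts about the limit flows. First, the pressure satisfies $-\Delta(p+|v|^2/2)=\nc(\omega v^\perp)$, and $\int\omega v\,dx=0$ because the Biot--Savart kernel is odd. If $p$ is normalized to vanish at infinity, then $p$, $\nabla p$ and $\pt p$ are $O(|x|^{-2})$, and so they are bounded in $L^2$.

Second, \eqref{sound} is the wave equation with speed $1/(\sqrt2M)$. Hence $(\sigma,\nabla\psi)$ is bounded in every $H^k$. By the two-dimensional dispersive estimate, it is $O((1+t/M)^{-1/2})$ in every $W^{k,\infty}$. Interpolation gives
\be\label{def:m}
\begin{gathered}
\kappa(t):=\|(\sigma,\nabla\psi)\|_{W^{2,4}}\le C(1+t/M)^{-1/4},\\
\fm:=M+\int_0^T\kappa\,dt\le CM^{1/4}.
\end{gathered}
\ee
If $\sigma_0=\psi_0=0$, then $\fm=M$.

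\begin{theorem}\label{thm:uniform}
Under the assumptions of Theorem \ref{thm:main}, the estimates \eqref{main:E} and \eqref{main:j} hold with $\delta=\delta_0+\sqrt{(\log N)/N}+\fm$.
\end{theorem}

The proof combines Theorem \ref{thm:stress} with a precise form of \eqref{def:tS}. Without sound, the underlying computation is that of \cite{Se}.

\begin{lemma}\label{lem:energy}
For $0\le t\le T$,
\[
\begin{split}
\cE(t)\le{}&\cE(0)-\int_0^t\!\!\int\nabla v:\tS\,dx\,dt'+C\int_0^t\Bigl(G+\kappa\,\cE+\kappa N\sqrt\cE\Bigr)dt'\\
&+CMN\Bigl(\sqrt{G(0)}+\sqrt{G(t)}\Bigr)+C(1+\fm^2N^2).
\end{split}
\]
\end{lemma}
\begin{proof}
Write $\simeq$ for equality up to the divergence of a field in $C([0,T];L^2)$. Such a divergence disappears when tested against a cutoff $\chi(x/R)$ with $R\to\infty$, because $\nabla[\chi(x/R)]\rightharpoonup0$ in $L^2(\mR^2)$. All fluxes below are of this kind by \eqref{class}, since $\nabla u$ and $V$ lie in $L^4\cap L^\infty$.

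The integrand of $\cE$ is $e_0+e_1+e_2$, where
\begin{gather*}
e_0=\frac{|\nabla u|^2}2+\frac{(\rho-1)^2}{4\ep^2},\qquad e_1=-NV\cdot j+\frac{N^2}2\rho|V|^2,\\
e_2=\frac{a^2-(\rho-1)^2}{4\ep^2}.
\end{gather*}
Local conservation of energy reads $\pt e_0=\nc\,\mathrm{Re}(\pt\bar u\nabla u)\simeq0$. We have $j-N\rho V=|u|z$ and $S=\tS+N(j\otimes V+V\otimes j)-N^2\rho V\otimes V$. With these identities, \eqref{laws} and \eqref{sound} give
\begin{align*}
\pt e_1&\simeq-\nabla V:\tS-N|u|z\cdot(\pt V+V\cn V)+\frac{\rho V\cn\rho}{2\ep^2}+\frac{\rho-1}4\Delta^2\psi,\\
\pt e_2&\simeq\frac{a\Delta\psi}{2\ep^2}-\frac{j\cdot\nabla\sigma}{2\ep}.
\end{align*}
By \eqref{Euler} and \eqref{sound},
\[\pt V+V\cn V=-\nabla p-\frac{\nabla\sigma}{2M}+f,\qquad f:=v\cn\nabla\psi+\nabla\psi\cn V .\]
The terms with negative powers of $\ep$ add up to
\[
\frac{\rho V\cn a+a\Delta\psi}{2\ep^2}\simeq-\frac{a^2\Delta\psi}{4\ep^2}-\frac N{2\ep}\,a\,\nc(\sigma V),
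\]
where we inserted $\rho=1+M\sigma+a$. Consequently
\be\label{dE}
\begin{split}
\frac{d\cE}{dt}={}&-\int\nabla v:\tS\,dx-\int\Bigl(\nabla^2\psi:\tS+\frac{a^2\Delta\psi}{4\ep^2}\Bigr)dx-N\langle|u|z,f\rangle\\
&-\frac N{2\ep}\langle a,\nc(\sigma V)\rangle+\frac14\langle\rho-1,\Delta^2\psi\rangle+N\langle|u|z,\nabla p\rangle .
\end{split}
\ee

The second term is at most $C\kappa\cE$. Note that $\ell\le CM+2\ep\sqrt G$ and $\|f\|+\|f\|_{L^4}\le C\kappa$. Since $\int\rho|f|^2dx\le\|f\|^2+\ell\|f\|_{L^4}^2$ and $M\le1$, the third term is at most
\[C\kappa N\sqrt\cE\,(1+\ell)\le C\kappa(N\sqrt\cE+\cE).\]
The fourth is at most $C\kappa N\sqrt\cE$, and the fifth is at most $C\ell\le C(1+G)$.

For the last term, use $|u|z=w-N(a+M\sigma)V$ and \eqref{eq:fast}:
\[
N\langle|u|z,\nabla p\rangle=\frac d{dt}N^2\langle a,p\rangle-N^2\langle a,\pt p+V\cn p\rangle-MN^2\langle\sigma,V\cn p\rangle .
\]
Here $N^2\|a\|\le2MN\sqrt G\le G+M^2N^2$, and the final term is at most $CMN^2\kappa$. Integrating \eqref{dE} in time gives the lemma.
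\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
First assume \eqref{dilute}. The function $Y$ is continuous and $Y(0)\le N^2$. Let $[0,t_*]\subset[0,T]$ be the largest interval on which $Y\le N^3$. On this interval $G\le C\cD$, and $\cE\le C\ep^{-3/20}$ by \eqref{crude}. Moreover $M\le\ep^{19/20}$ and $\fm\le C\ep^{1/5}$. So all terms of Lemma \ref{lem:energy} that contain $\kappa$, $M$ or $\fm$ are bounded by a constant.

Apply Theorem \ref{thm:stress} with $\Sigma$ the symmetric part of $\nabla v$. Its trace is zero, so the self-energy drops out, and
\[Y(t)\le Y(0)+C+C\int_0^t\cD\,dt'\qquad\mbox{for }t\le t_* .\]
Gronwall's lemma gives
\[\cD(t)\le C\cD(0)\le C(\delta_0^2N^2+N\log N).\]
For $N\ge N_0$ this is less than $N^3$. Hence $t_*=T$, and \eqref{main:E} holds. Estimate \eqref{main:j} follows from Corollary \ref{cor:strong} and $\|a\|/M\le2\sqrt G/N$.

Now let $N>\ep^{-1/20}$. Then $\lep\le20\log N$, so $\cE(0)\le C\delta^2N^2$, and we argue directly as in \cite{Se}. In Lemma \ref{lem:energy}, bound $|\int\nabla v:\tS\,dx|$ and $G$ by $C\cE$. Use also
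\[
\kappa N\sqrt\cE\le\frac\kappa\fm(\cE+\fm^2N^2),\qquad CMN\sqrt G\le\frac12\cE+C'M^2N^2 .
\]
Since $\int_0^T\kappa\,dt\le\fm\le C$, Gronwall's lemma gives $\cE\le C\delta^2N^2$ on $[0,T]$. This proves \eqref{main:E} and the bound on the density. It also gives $\|z\|\le C\delta N$ and $\ell\le CM$. By \eqref{pointwise},
\[\|w-z\|_{L^{4/3}}\le C(\ell^{1/2}\|z\|+N\ell)\le C\delta N,\]
which completes the proof of \eqref{main:j}.
\end{proof}

\begin{remark}\label{rem:data}
Condition \eqref{prepared} can be met for all $N\le1/\ep$. Take $\sigma_0=0$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi(s)=s$ near $0$ and $\chi(s)=1$ for $s\ge1$. Draw $x_1,\dots,x_N$ independently with density $\omega_0/2\pi$, and set
\[u_0:=e^{iN\psi_0}\prod_{i=1}^N\chi\Bigl(\frac{|x-x_i|}\ep\Bigr)\frac{x-x_i}{|x-x_i|}.\]
Then $u_0\in U+H^\infty$, with $x_*$ the barycenter of the $x_i$. Let $B_i$ be the disc of radius $\ep$ about $x_i$. Let $k_i:=(x-x_i)^\perp/|x-x_i|^2$ outside $B_i$ and $k_i:=0$ inside. With $F:=\sum_i(k_i-v(0))$ and $H:=\ep^{-1}\sum_i\one_{B_i}$, we have
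\[\cE(0)\le\frac12\|F\|^2+C\int(|F|H+H^2)\,dx .\]
Now $\|k_i-v(0)\|^2\le2\pi\lep+C$ and $\|\mathbf Ek_i-v(0)\|\le C\ep$, while $\mathbf E|k_i(x)|\le C$ for all $x$. By independence,
\[
\mathbf E\|F\|^2\le2\pi N\lep+CN,\qquad\mathbf E\int(|F|H+H^2)\,dx\le C(\ep N^2+N).
\]
So some choice of the points gives $\cE(0)\le\pi N\lep+CN$.
\end{remark}

\section{Extension to Inhomogeneous Condensates}\label{sec:lake}
A condensate with background density $A=e^h$ is described by the weighted equation (see \cite{JSm,DS})
\be\label{GPA}
iN\pt u+\frac1{2A}\nc(A\nabla u)=\frac{A(|u|^2-1)}{2\ep^2}\,u .
\ee
The self-energy of a vortex now depends on its position. For bounded $N$, Jerrard and Smets \cite{JSm} showed that vortices drift along the level lines of $A$. For $N\gg\lep$, Duerinckx and Serfaty \cite{DS} showed that the drift is negligible and the limit is the lake equation. We derive the limit in which both effects are present. Put
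\[\lambda:=\frac{\lep}{2N},\qquad W:=-\lambda\nabla^\perp h,\]
and consider
\be\label{lake}
\pt v+v\cn v+\lambda\omega\nabla h+\nabla p=0,\qquad\nc(Av)=0,\qquad\omega=\curl v .
\ee
Its vorticity equation is $\pt\omega+\nc\bigl(\omega(v+W)\bigr)=0$. Thus $\omega/A$ is transported by $v+W$.

\begin{theorem}\label{thm:lake}
Let $h$ and $\lambda h$ range in a bounded subset of $C_c^\infty(\mR^2)$. Let $v$ be a solution of \eqref{lake} on $[0,T]$ that vanishes at infinity and is bounded with all its derivatives, uniformly in $\ep$ and $N$. Assume that $\omega$ is supported in a fixed disc and has integral $2\pi$. There are constants $N_0,C$, depending only on these bounds and on $T$, with the following property. Suppose $N_0\le N\le\ep^{-1/20}$, and let $u$ solve \eqref{GPA}, \eqref{class}. Define $Y$ by \eqref{def:EA}--\eqref{def:Y} with $\sigma=\psi=0$, and suppose $Y(0)\le\delta_0^2N^2$ with $\delta_0\in[0,1]$. Then on $[0,T]$,
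\[
\frac{\max(Y,0)}{N^2}+\Bigl\|\frac jN-v\Bigr\|^2_{L^2+L^{4/3}}\le C\Bigl(\delta_0^2+\frac{\log N}N\Bigr).
\]
\end{theorem}

This covers a fixed background when $N\ge c\lep$. For smaller $N$ it covers backgrounds with $h=O(N/\lep)$.

\begin{proof}
Outside a fixed disc, $v$ is free of curl and divergence, with circulation $2\pi$ and flux zero. So $v=x^\perp/|x|^2+O(|x|^{-2})$, and $\nabla v$, $\pt v$ are $O(|x|^{-2})$ together with all their derivatives. By \eqref{lake} the same holds for $\nabla p$. We normalize $p$ so that $p$ and $\pt p$ are $O(|x|^{-1})$.

The conservation laws of \eqref{GPA} are $NA\pt\rho+\nc(Aj)=0$ and
\[
N\pt j+\frac{\nc(AS)}A+\frac{(\rho-1)^2}{4\ep^2}\nabla A=\nabla\Bigl(\frac{\nc(A\nabla\rho)}{4A}-\frac{A(\rho^2-1)}{4\ep^2}\Bigr).
\]
They imply \eqref{eq:fast} and \eqref{eq:slow}. As before, we work on the largest interval $[0,t_*]$ where $Y\le N^3$. There $G\le C\cD$ and $\ell\le C\ep N^{3/2}$.

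Integration by parts in \eqref{def:J} gives $\pi\lep\cJ(A)=\pi N\lep+N\int AW\cdot j\,dx$. Both $Av$ and $AW$ are divergence-free, and $W\cdot\nabla A=0$. The computation of $\pt e_0$ and $\pt e_1$ in Lemma \ref{lem:energy}, now with the weight $A$, and the momentum equation tested against $AW$ give
\begin{gather*}
\frac{d\cE}{dt}=-\int A\nabla v:\tS\,dx-N\langle A|u|z,\pt v+v\cn v\rangle+O(G),\\
\frac d{dt}N\int AW\cdot j\,dx=\int A\nabla W:S\,dx .
\end{gather*}
Insert $S=\tS+N|u|(z\otimes v+v\otimes z)+N^2\rho\,v\otimes v$. Then replace $|u|z$ by $w$ and $\rho$ by $1$, at a cost of $O(N^2\ell)=O(1)$. With $\Sigma$ the symmetric part of $A\nabla(v+W)$, we obtain
\be\label{dY}
\begin{split}
\frac{dY}{dt}={}&-\int\Sigma:\tS\,dx-N^2\int A\nabla W:v\otimes v\,dx\\
&-N\bigl\langle Aw,\pt v+v\cn v+(\nabla W+\nabla W^T)v\bigr\rangle+O(\cD).
\end{split}
\ee

This time $\tr\Sigma=-g$, where $g:=v\cdot\nabla A$. By Theorem \ref{thm:stress}, after integration in time the first term of \eqref{dY} may be replaced by
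\be\label{trace}\pi\lep\,\cJ(g)=\lambda N^2\int g\,\omega\,dx-\lambda N\langle w,\nabla^\perp g\rangle .\ee
The terms of order $N^2$ then cancel. Indeed, $v\cn v=\omega v^\perp+\nabla|v|^2/2$, so
\[\int A\nabla W:v\otimes v\,dx=-\int AW\cdot(v\cn v)\,dx=\lambda\int g\,\omega\,dx .\]
For the terms of order $N$, we use the pointwise identity
\[
\sum_k\bigl((\nabla^\perp h)_k\nabla v_k+\pa_kh\,\nabla^\perp v_k\bigr)-(\nc v)\nabla^\perp h=\omega\nabla h,
\]
which is checked componentwise. Since $\nc v=-v\cdot\nabla h$, it gives
\[(\nabla W+\nabla W^T)v+\lambda A^{-1}\nabla^\perp g=\nabla(v\cdot W)+\lambda\omega\nabla h .\]
By \eqref{lake}, the terms of order $N$ in \eqref{dY} and \eqref{trace} therefore add up to $N\langle Aw,\nabla P\rangle$, where $P:=p-v\cdot W$.

Cut off smoothly at $|x|\sim N$ to write $P=P_1+P_2$, with
\[\|P_1\|+\|\pt P_1\|\le C\sqrt{\log N},\qquad\|\nabla P_2\|_{H^1}\le C/N .\]
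By Lemma \ref{lem:currents}, $P_2$ contributes at most $CZ\le C\cD$. The contribution of $P_1$ equals $N^2\langle AP_1,\pt\rho\rangle$. After integration by parts in time, its integral is at most $CN^2\sqrt{\log N}\,\sup\ell\le C$.

Altogether, $Y(t)\le Y(0)+C+C\int_0^t\cD\,dt'$ on $[0,t_*]$. Gronwall's lemma gives $\cD\le C(\delta_0^2N^2+N\log N)<N^3$, so $t_*=T$. Corollary \ref{cor:strong} completes the proof.
\end{proof}

\end{document}
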